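\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\om}{\omega}\newcommand{\Om}{\Omega}\newcommand{\ep}{\epsilon}
\newcommand{\caM}{\mathcal M}\newcommand{\caS}{\mathcal S}\newcommand{\caD}{\mathcal D}
\newcommand{\caK}{\mathcal K}\newcommand{\caF}{\mathcal F}\newcommand{\caP}{\mathcal P}
\newcommand{\E}{\mathbb E}\newcommand{\sW}{\mathsf W}\newcommand{\en}{\mathsf s}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}

\begin{document}

\begin{center}
{\large\bf Approach to Planck's law for the massless spin-boson model\\ in a closed cavity}
\end{center}
\begin{center}
Claude\\
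Autonomous unpublished manuscript
\end{center}

\begin{abstract}
A finite-level atom is coupled to massless bosons in a large closed cavity with weak dispersion. The coupling has any fixed strength, there is no reservoir, and the Hamiltonian is not random. The field starts in a quasi-free state with an arbitrary positive continuous spectrum. We prove that, in the limit of a large cavity, the spectrum after $m$ round trips is the $m$-th iterate of a nonlinear map determined by scattering off the atom. We then prove that these iterates converge to Planck's law, and that the atom tends to equilibrium at the same temperature. This temperature lies between the two that are fixed by the initial entropy and by the initial energy. Thus a single atom suffices to make cavity radiation black.
\end{abstract}

\section{Model and result}

An atom in infinite space relaxes because the bosons that it emits do not come back. For the massless spin-boson model at small coupling, De Roeck and Kupiainen proved this in \cite{DK1,DK2}, and their bounds led to asymptotic completeness \cite{DGK,FS}. Here we enclose the system in a cavity, so that the bosons do come back, and we give the field a positive energy density. Then it is the field that has to relax. We show that it relaxes to black-body radiation. Earlier work is reviewed in Section \ref{sec:disc}.

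\subsection{The model}

The atom has Hilbert space $\mathbb C^d$, $2\le d<\infty$, a Hamiltonian $H_{\rm S}$, and a Hermitian coupling matrix $D$ with $\|D\|\le1$. We choose the unit of time so that the coupled frequencies fill $B=(0,2\pi)$, and we write $\int F$ for $\int_BF(\om)\,d\om/2\pi$. In infinite space the Hamiltonian is
\begin{equation}
H=H_{\rm S}+d\Gamma(\om)+D\,\Phi(g),\qquad \Phi(h)=a(h)+a^*(h),
\end{equation}
on $\mathbb C^d\otimes\caF$, with $\caF$ the bosonic Fock space over $L^2(B,d\om/2\pi)$. This is the model of \cite{DK2} without the modes that do not couple. The coupling constant is included in the form factor $g$.

In the cavity, the frequencies are the solutions $\om_l\in B$ of
\begin{equation}
\Theta(\om_l)=2\pi l,\quad l=1,2,\dots,\qquad \Theta(\om)=L\om+\ell\vartheta(\om).
\end{equation}
Here $L$ is the duration of a round trip, and $\ell\vartheta$ is the phase due to dispersion in the medium or the wall. One may think of a waveguide, or of the $s$-waves in a sphere of diameter $L$ centred at the atom. Let $b_l$ annihilate mode $l$, and put $w_l=1/\Theta'(\om_l)$ and $b(h)=\sum_lw_l^{1/2}\overline{h(\om_l)}\,b_l$. The cavity Hamiltonian is
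\begin{equation}
H_L=H_{\rm S}+\sum_l\om_lb_l^*b_l+D\,\Phi_L(g),\qquad \Phi_L(h)=b(h)+b^*(h).
\end{equation}
The initial density matrix is
\begin{equation}
\rho_0=\rho_{\rm S}\otimes\bigotimes_l(1-q_l)\,q_l^{\,b_l^*b_l},\qquad q_l=\frac{n_0(\om_l)}{1+n_0(\om_l)} .
\end{equation}
The atomic state $\rho_{\rm S}$ is arbitrary, and $n_0$ is any function that is continuous on $[0,2\pi]$ and positive on $B$. We put $\rho_t=e^{-itH_L}\rho_0e^{itH_L}$.

\subsection{Assumptions}

The following assumptions are in force throughout. None of them is a smallness condition.

\begin{assumption}[Form factor]\label{as:g}
The function $g$ is continuous on $\mathbb R$, zero outside $B$, and smooth and positive on $B$. Its Fourier transform $u(t)=\int ge^{i\om t}$ satisfies $\int_{\mathbb R}(1+|t|)|u(t)|\,dt<\infty$.
\end{assumption}

In particular $g\in C^1(\mathbb R)$. An example is $\om^\gamma$ with $\gamma>1$, times a smooth ultraviolet cutoff. This is more infrared regularity than is used in \cite{DK2}. It includes the dipole coupling $\gamma=3/2$.

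\begin{assumption}[Effective coupling]\label{as:D}
The matrices $D$ and $D'=i[H_{\rm S},D]$ generate the full matrix algebra, and $\inf\sigma(H)$ is not a degenerate eigenvalue.
\end{assumption}

Suppose that the off-diagonal entries of $H_{\rm S}$ are nonpositive in some eigenbasis of $D$. Then the second condition follows from the first by the Perron--Frobenius theorem, see e.g.\ \cite{Sp}. Hence for a two-level atom the whole assumption reduces to $[H_{\rm S},D]\ne0$.

\begin{assumption}[Dispersion]\label{as:th}
The function $\vartheta$ is odd, real analytic on $[-2\pi,2\pi]$, and not linear. The limit $L\to\infty$ is taken with $\ell\to\infty$ and $\ell/L\to0$.
\end{assumption}

\subsection{Results}

A \emph{spectrum} is a function $n\ge0$ on $B$ with $0<\int\om n<\infty$. A field is \emph{quasi-free with spectrum $n$} if its Weyl operators have expectation
\[
\chi_n(h)=\exp\Big(-\frac12\int|h|^2(1+2n)\Big).
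\]
In Section \ref{sec:steady} we show that such a field, falling on the atom in infinite space, determines a steady state $\la\cdot\ra_n$. The outgoing field need not be quasi-free, but its two-point function defines a spectrum $\caS n$. The map $\caS$ does not depend on the cavity. We put $n_m=\caS^mn_0$ and $h_t=e^{i\om t}h$.

\begin{theorem}[Kinetic limit]\label{thm:kin}
For each $m=0,1,2,\dots$ the following hold as $L\to\infty$.
\begin{enumerate}
\item For $F\in C^1[0,2\pi]$ and $0\le x\le1$,
\[
\frac1L\sum_lF(\om_l)\Tr\big[\rho_{(m+x)L}\,b_l^*b_l\big]\longrightarrow\int F\,\big((1-x)n_m+xn_{m+1}\big).
\]
\item For each matrix $X$, $\Tr[\rho_{\tau L}X]\to\la X\ra_{n_m}$ in $L^1([m,m+1],d\tau)$.
\item For $m\ge1$, $0<y<1$ and $h\in C_c^\infty(B)$, $\Tr[\rho_{(\tau-y)L}\,e^{i\Phi_L(h_{yL})}]\to\chi_{n_m}(h)$ in the same sense.
\end{enumerate}
\end{theorem}

Item 3 says that the field in the bulk of the cavity is locally quasi-free. Next, let
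\[
n^\beta(\om)=\frac1{e^{\beta\om}-1},\qquad \en(n)=(1+n)\log(1+n)-n\log n .
\]

\begin{theorem}[Planck's law]\label{thm:planck}
The energy $\int\om n_m$ is constant and the entropy $\int\en(n_m)$ is nondecreasing in $m$. There is $\beta\in(0,\infty)$ such that, for all matrices $X$,
\[
\lim_{m\to\infty}\int g^2\,|n_m-n^\beta|=0,\qquad\lim_{m\to\infty}\la X\ra_{n_m}=\la X\ra_{n^\beta}.
\]
It satisfies
\begin{equation}\label{eq:beta}
\int\en(n^\beta)=\lim_{m\to\infty}\int\en(n_m)\ge\int\en(n_0),\qquad\int\om n^\beta\le\int\om n_0 .
\end{equation}
\end{theorem}

The state $\la\cdot\ra_{n^\beta}$ is a $\beta$-KMS state of the coupled system. Together, the theorems give
\[
\lim_{\tau\to\infty}\lim_{L\to\infty}\frac1L\sum_lF(\om_l)\Tr[\rho_{\tau L}\,b_l^*b_l]=\int\frac{F(\om)}{e^{\beta\om}-1},\qquad F\in C_c^1(B).
\]
We expect equality in the last inequality of \eqref{eq:beta}, but we do not prove it. Our argument excludes condensation of energy anywhere in $B$. It does not exclude that, as $m\to\infty$, some energy drifts to the two endpoints of $B$, where the coupling vanishes. We obtain no rates of convergence.

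\subsection{Discussion}\label{sec:disc}

Planck argued that a tiny particle of carbon turns any radiation in a mirror cavity into black radiation \cite[\S52]{Pl}. His harmonic resonators cannot do so, as Ehrenfest pointed out \cite{Eh}, and Einstein's derivation \cite{Ei} postulates transition rates. The theorems above derive the effect from the Schr\"odinger equation, with one atom in place of the carbon.

Rigorous work on this model has mostly concerned an infinite field that is already in equilibrium. At positive temperature and small coupling, return to equilibrium is proved in \cite{JP,BFS,DK0}; at zero temperature, see \cite{DK1,DK2,DGK,FS}. There the field imposes its state on the atom. Here the atom changes the state of the field by a macroscopic amount, and the temperature is an outcome.

For isolated quantum systems, thermalisation is known for certain free models \cite{Ta1}, for weak random perturbations \cite{Ta2}, and for typical initial states at high temperature \cite{PC}. The recent paper \cite{Pr} names interacting systems with macroscopically nonuniform initial states as an open problem. Derivations of wave kinetic equations \cite{LS,DH} let the nonlinearity tend to zero, whereas ours is fixed. A numerical study of the cavity problem is \cite{WCB}. We know of no earlier proof of Theorem \ref{thm:kin} or \ref{thm:planck}, even at small coupling.

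Several ingredients are borrowed. That a quasi-free field is the vacuum plus classical noise is due to Glauber \cite{Gl}. That an open system becomes a function of its input if some input resets it is the theme of \cite{KM,GKL}, for Markov chains. That dispersion makes a field quasi-free goes back to \cite{LR}. Compactness by comparison with both the incoming and the outgoing field is akin to the double Duhamel argument \cite{Tao}. At small coupling, Proposition \ref{prop:vac} below is a result of \cite{DK1}.

\subsection{Strategy of the proof and outline of the paper}

\subsubsection{Loss of memory}
The classical noise in the incoming field is occasionally almost zero for a long time. During such a quiet interval the atom sees the vacuum and falls into its ground state. As a result, its Heisenberg operators are approximately local functions of the incoming field, and also of the outgoing field. This is shown in Section \ref{sec:open}. It replaces all expansions in the coupling.

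\subsubsection{Successive round trips}
In Section \ref{sec:kin} we approximate those functions by polynomials. The field that returns to the atom is then a polynomial in the initial field. Its higher cumulants are oscillatory integrals, and they vanish because $\vartheta$ is not linear. So the argument can be repeated in each round trip.

\subsubsection{The long-time limit}
Scattering conserves entropy, and the passage to a quasi-free state increases it. For $m\to\infty$ the outgoing field must therefore be quasi-free already. One algebra then carries two quasi-free descriptions. Comparing them gives $q'(\om_1+\dots+\om_k)=\prod_iq(\om_i)$ with $q=n/(1+n)$, wherever the amplitude for the process $k\to1$ is nonzero. Boundedness of $D$ forces infinitely many amplitudes to be nonzero, and causality makes them nonzero almost everywhere. This yields Planck's law in Section \ref{sec:planck}.

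\subsection{Notation}
Scalar products and $a(h)$ are antilinear in the first argument, $a^\#$ is $a$ or $a^*$, and $W(h)=e^{i\Phi(h)}$. We let $\caD=C^1[0,2\pi]$ with the norm $\|h\|_\caD=\|h\|_2+\|hg\|_{H^1}$. Then $\int|\la h,g_t\ra|dt\le C\|h\|_\caD$. Both $C_c^\infty(B)$ and the trigonometric polynomials are dense in $\caD$. The letter $X$ always denotes a $d\times d$ matrix. We abbreviate `uniformly integrable' to u.i.

\section{The atom in infinite space}\label{sec:open}

\subsection{Modes and propagators}

The functions $e^{ij\om}$, $j\in\mathbb Z$, are an orthonormal basis. With $a_j=a(e^{ij\om})$ we have $\Phi(g_t)=\sum_ju(t-j)a_j^*+{\rm h.c.}$, so mode $j$ meets the atom around time $j$. Given a real function $\xi$, the \emph{drive}, let $U(t,s)=U_\xi(t,s)$ be the propagator of $H_{\rm S}+D(\Phi(g_t)+\xi(t))$. Put
\[
X(t,s)=U(t,s)^*XU(t,s),\qquad \bar X(t,s)=d^{-1}\Tr_{\mathbb C^d}X(t,s).
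\]
Expanding in $H_{\rm S}$ writes $X(t,s)$ as an integral of the operators
\begin{equation}\label{eq:dyson}
\exp i\int f(v)\big(\Phi(g_v)+\xi(v)\big)dv
\end{equation}
against a finite matrix-valued measure that does not depend on $\xi$. Here $f$ runs over step functions supported between $s$ and $t$, with $|f|\le2$. We call this the \emph{Dyson form}. With $f_h(t)=2\im\la h,g_t\ra$,
\begin{gather}
U(t,s)^*a(h)U(t,s)=a(h)-i\int_s^t\la h,g_v\ra D(v,s)\,dv,\label{eq:heis}\\
W(h)^*U_\xi W(h)=U_{\xi+f_h}.\label{eq:cov}
\end{gather}

Let $\|\Psi\|_*=\sup_j\|a_j^*\Psi\|$. Vectors may carry an auxiliary tensor factor, so mixed states are included. By \eqref{eq:heis}, a propagator increases $\|\cdot\|_*$ at most by the factor $1+\|u\|_1$. To \emph{cut} an operator to $I\subset\mathbb Z$ means to drop the other modes from $\Phi(g_t)$. If $I$ contains all integers within distance $r$ of the time interval, Duhamel's formula gives
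\begin{equation}\label{eq:cut}
\|(U-U^{\rm cut})\Psi\|\le2\eta(r)\|\Psi\|_*,\qquad\eta(r)=\int_{|t|\ge r}(1+|t|)|u(t)|\,dt .
\end{equation}
This is uniform in the drive and in the length of the time interval. A vector is \emph{empty on $I$} if the modes in $I$ are in the vacuum. Projecting on such vectors does not increase $\|\cdot\|_*$.

In the two situations below we have Heisenberg operators $X(t)$ and an incoming field $c$, obtained by letting $s\to-\infty$. Adding $f\in L^1(\mathbb R)$ to the drive conjugates $X(t)$ with the time-ordered exponential of $-i\int_{-\infty}^tf(v)D(v)dv$. Call the result $X_f(t)$. Then
\begin{equation}\label{eq:resp}
D_f(0)=D(0)+\sum_{k\ge1}\frac1{k!}\int r_k(s)f(s_1)\cdots f(s_k)\,ds .
\end{equation}
The symmetric kernel $r_k$ is a multiple commutator of $D$'s. It has norm at most $2^k$ and support in $(-\infty,0]^k$. By \eqref{eq:cov}, conjugation with an incoming Weyl operator gives $X_{f_h}(t)$. Differentiating in $h$, we get for $h_i\in C_c^\infty(B)$
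\begin{equation}\label{eq:comm}
[\cdots[D(0),c^*(h_1)],\dots,c^*(h_k)]=\int\hat r_k(\om)\prod_i(gh_i)(\om_i),\qquad\hat r_k(\om)=\int r_k(s)e^{-i\om\cdot s}ds,
\end{equation}
in the sense of distributions. We write $\Sigma=\om_1+\dots+\om_k$.

\subsection{Relaxation in the vacuum}

\begin{proposition}\label{prop:vac}
$H$ has a unique normalised eigenvector $\psi_0$, up to a phase. For every unit vector $\Psi$, the reduced state of $\Psi_t=e^{-itH}\Psi$ on the atom and any finite set of modes tends in trace norm to that of $\psi_0$, as $t\to\pm\infty$ in $\mathbb Z$.
\end{proposition}

\begin{proof}
Let $X(t)=e^{itH}Xe^{-itH}$ and, for $h\in\caD$,
\begin{equation}\label{eq:apm}
a^\pm(h)=a(h)-i\int_0^{\pm\infty}\la h,g_v\ra D(v)\,dv .
\end{equation}
By \eqref{eq:heis} these fields obey the canonical commutation relations and evolve by $h\mapsto h_t$. Let $\caK$ be the common kernel of all $a_j^+$ and $a^-_j$. The numbers $\ep_j=\int_{|t|\ge|j|}|u|\,dt$ are summable, and
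\begin{equation}\label{eq:eps}
\|a_j^--a_j\|\le\ep_j,\qquad\|a_{-j}^+-a_{-j}\|\le\ep_j,\qquad\|a_j\Psi_t\|\le\|a_{j+t}\Psi\|+\ep_j\qquad(j,t\ge0).
\end{equation}
On the unit ball of $\caK$ we thus have $\|a_j\psi\|\le\ep_j$ for all $j$, so this ball is compact. Hence $\caK$ is spanned by finitely many eigenvectors.

\emph{Step 1: limit points.} Let $\Psi$ be in the domain of the number operator. The field energy of $\Psi_t$ is bounded, and $\int\|a(h_v)\Psi_t\|^2dv=\la\Psi_t,d\Gamma(|h|^2)\Psi_t\ra$. If $h$ vanishes near $0$, Fatou's lemma gives $\int\|a^\pm(h_v)\Psi\|^2dv<\infty$. By uniform continuity $a^\pm(h_v)\Psi\to0$ as $|v|\to\infty$, and by density this holds for all $h\in\caD$. It follows that $W^\pm(h_v)\to e^{-\|h\|^2/2}$ weakly, so every eigenvector lies in $\caK$.

It also follows that $a_j^\pm\Psi_t\to0$, whence $\limsup_t\|a_j\Psi_t\|\le\ep_j$ for all $j$. So every limit point of the reduced states on finitely many modes comes from a density matrix on $\mathbb C^d\otimes\caF$. The integral in \eqref{eq:apm} can be cut to finitely many modes, so this density matrix is annihilated by the $a_j^\pm$. It is supported in $\caK$. It remains to prove $\dim\caK=1$.

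\emph{Step 2: completeness.} Let $E_t$ project on the common kernel of the $a_j^+$ with $j\ge t$. It is a limit of operators $U(T,0)^*\Pi\,U(T,0)$, with $\Pi$ a vacuum projection for finitely many modes. By \eqref{eq:cut}, the number $\la\Psi,E_t\Psi\ra=\la\Psi_t,E_0\Psi_t\ra$ is determined up to $C\eta(r)$ by the state of the atom and the modes $j\ge-r$. By \eqref{eq:eps} these states, for $t\ge0$, are precompact in trace norm. So Step 1 gives $E_t\Psi\to\Psi$ as $t\to\infty$. Also $\sum_{j<t}\|a_j^+\Psi\|^2<\infty$. Thus the number operator of $a^+$ is densely defined, and $a^+$ is a multiple of the Fock representation.

If $\psi$ is a vacuum for $a^+$, its forward orbit is precompact by the last two bounds in \eqref{eq:eps}; for the last one, approximate $\psi$ by vectors $\Psi$ as above. So $\psi$ lies in the pure point subspace $\caK$. The same holds for $a^-$. Using $a^-$, we identify the Hilbert space with $\caK\otimes\caF$, and $H$ with $H|_\caK+d\Gamma(\om)$.

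\emph{Step 3: no excited eigenvalue.} Let $\psi,\psi'\in\caK$ have eigenvalues $E>E'$. The equation $(a^+(h)-a^-(h))\psi=0$ reads $(\bar hg)(E-H)D\psi=0$. So $D\psi$ has no spectral weight in $E-B$. By \eqref{eq:comm} with $c=a^-$, the distribution $\la\psi,\hat r_k\psi'\ra$ vanishes on $\{\om\in B^k:E-E'-\Sigma\in B\}$. This open set is nonempty for large $k$, and then $\la\psi,r_k\psi'\ra=0$ by Lemma \ref{lem:causal}.

Thus $f\mapsto\la\psi,D_f(0)\psi'\ra$ is a bounded polynomial, hence a constant $\kappa$. Translating and differentiating in time gives $\la\psi,D'_f(0)\psi'\ra=i(E-E')\kappa$ for all $f$. A short pulse $f$ of area $\theta$ just before time $0$ turns $D'$ into $e^{i\theta D}D'e^{-i\theta D}$, whose mean over $\theta\in\mathbb R$ is zero. So $\kappa=0$, and $\la W^-(h)\psi,DW^-(h)\psi'\ra=0$ for all $h$.

An operator on $\caF$ is determined by its expectations in coherent states. Hence $D$ commutes with $H|_\caK\otimes1$. So do $D(t)$, $D'$, $W^-(h)$ and, by \eqref{eq:apm}, $W(h)$. These operators act irreducibly, so $H|_\caK$ is the scalar $\inf\sigma(H)$. Assumption \ref{as:D} gives $\dim\caK=1$.
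\end{proof}

\subsection{Loss of memory}

Let $\delta_r$ be the distance from $\psi_0$ to the vectors that are empty outside $[-r,r]$; it tends to zero. Project $\psi_0$ on those vectors and normalise. This gives a rank-one projection for the atom and the modes in $[-r,r]$. Tensor it with the identity, shift the modes by $T\in\mathbb Z$, and call the result $Q_r(T)$.

\begin{lemma}\label{lem:reset}
Let $\ep,M,J>0$ and $\delta_r\le\ep$. For all large integers $T$ the following holds. If $\|\Psi\|\le1$, $\|\Psi\|_*\le M$, and $\Psi$ is empty on $\pm(J,2T]$, then $\|(1-Q_r(\pm T))U_0(\pm T,0)\Psi\|\le2\ep$.
\end{lemma}

\begin{proof}
Take the upper sign, and cut the propagator to $[-r',2T]$, with $M\eta(r')$ much smaller than $\ep$. We may then replace the state of all modes outside $[-r',J]$ by the vacuum, and undo the cut. The resulting density matrices lie in a trace-norm compact set that does not depend on $T$. Proposition \ref{prop:vac} holds uniformly on such a set, and $U_0(T,0)=e^{iTd\Gamma(\om)}e^{-iTH}$.
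\end{proof}

Call an interval $I$ \emph{$\ep$-quiet} if $\int_I|\xi|\,dt<\ep$.

\begin{lemma}[Loss of memory]\label{lem:forget}
For all $\ep,M,T'>0$ there is $T$ with the following property. Let $I$ be an $\ep$-quiet interval of length $T$ that separates $t$ from $s$ and $s'$. Let $\|X\|,\|\Psi\|\le1$ and $\|\Psi\|_*\le M$, and let $\Psi$ be empty on $I$. Then
\begin{equation}\label{eq:forget}
\|(X(t,s)-\bar X(t,s'))\Psi\|\le C\ep
\end{equation}
with an absolute constant $C$. Moreover, $U(t,s)\Psi$ is within $C\ep$ of a vector that is empty on a subinterval of $I$ of length $T'$.
\end{lemma}

\begin{proof}
We take $s,s'<t$; the other case is symmetric. Write $\approx$ for equality up to $C\ep$. We may assume $\xi=0$ on $I$. All vectors to which we apply \eqref{eq:cut} or Lemma \ref{lem:reset} have $\|\cdot\|_*\le M'$, a fixed multiple of $M$.

Choose $r$ with $M'\eta(r)\le\ep$ and $\delta_r\le\ep$, and use Lemma \ref{lem:reset} with $J=r$. Choose $T_1$ so that it applies with radius $r$ and the lower sign. Take $R>2T_1+r+T'$. Choose $T_2>R$ so that it applies for all $T\ge T_2$ with the radii $r,R$ and the upper sign. We may take $I=[-T_1-T_2,T_1+T_2]$.

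Let $\Psi_v=U(v,s)\Psi$. At the left endpoint of $I$ this vector is, by \eqref{eq:cut}, nearly empty on $I$ except for the first $r+1$ modes. Hence, with $Q=Q_r(-T_1)$,
\[
\Psi_{-T_1}\approx Q\Psi_{-T_1},\qquad\Psi_0\approx Q_R(0)\Psi_0 .
\]
By the second relation, $\Psi_0$ is nearly empty on $[-R,-r)$. Cutting to $j\ge-r$ shows the same for $U(t,0)\Psi_0$, which is the last claim, and for $X(t,0)\Psi_0$. We can therefore apply Lemma \ref{lem:reset} backwards in time to $X(t,0)\Psi_0$. This gives
\[
X(t,-T_1)\Psi_{-T_1}\approx Q\,X(t,-T_1)\Psi_{-T_1}.
\]
Cut $X(t,-T_1)$ to $j\ge-T_1-r$. Since $Q$ has rank one on its tensor factor, $QX^{\rm cut}Q=ZQ$, where the contraction $Z$ acts only on the modes $j>-T_1+r$. So $X(t,-T_1)\Psi_{-T_1}\approx Z\Psi_{-T_1}$. Cut to $j\le-T_1+r$, the propagator $U(-T_1,s)$ commutes with $Z$. We obtain $X(t,s)\Psi\approx Z\Psi$.

The operator $Z$ depends neither on $s$ nor on $\Psi$, and it commutes with the unitaries $V$ of the atom. Since $\bar X(t,s')$ is the Haar average of $V^*X(t,s')V$, also $\bar X(t,s')\Psi\approx Z\Psi$.
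\end{proof}

\subsection{Steady states}\label{sec:steady}

Let $n$ be a spectrum. Let $z(h)$ be the centred, circular complex Gaussian process that is antilinear in $h$ and has $\E|z(h)|^2=\int|h|^2n$. On $L^2(z)\otimes\caF$, the field $c(h)=a(h)+z(h)$ is quasi-free with spectrum $n$ in the vector $\Om=1\otimes{\rm vacuum}$. Denote its Weyl operators by $\sW(h)$, their von Neumann algebra by $\caM$, and the state by $\la\cdot\ra$. The field $c$ acts on the atom like the field $a$ with the drive $\xi_n(t)=2\re z(g_t)$.

For Section \ref{sec:planck} we allow an extra drive $\zeta$, the \emph{background}. It is an independent, centred, stationary Gaussian process with frequencies in $[-2\pi,2\pi]$. The expectation $\la\cdot\ra$ is taken at fixed $\zeta$, and from now on $\E$ averages over $\zeta$.

\begin{proposition}\label{prop:steady}
For almost every $\zeta$, the operators $X(t,s)$ and $\bar X(t,s)$ with drive $\xi_n+\zeta$ converge strongly, as $s\to-\infty$, to the same limit $X(t)\in\caM$. The outgoing field
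\[
c^+(h)=c(h)-i\int_{\mathbb R}\la h,g_t\ra D(t)\,dt
\]
obeys the canonical commutation relations. Its Weyl operators $\sW^+(h)$, $h\in C_c^\infty(B)$, generate $\caM$.
\end{proposition}

\begin{proof}
The law of $\xi_n$ has full support in $C[0,T]$, since the Fourier transform of a nonzero measure on $[0,T]$ cannot vanish on a set of positive measure. So $[0,T]$ is $\ep$-quiet with a conditional probability $p(\zeta)>0$. Having absolutely continuous spectrum, $\xi_n$ is mixing. Hence the frequency of quiet integer translates of $[0,T]$ is the ergodic average of $p$, which is positive. Almost surely there are thus arbitrarily long and arbitrarily quiet intervals in the far past and the far future.

Fix such a drive, and let $\Psi$ have finitely many bosons in finitely many modes. Then \eqref{eq:forget} gives convergence on $\Psi$. The Dyson form shows that $\bar X(t,s)\in\caM$. The commutation relations follow from \eqref{eq:heis}.

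Next let $[t,T]$ contain a long quiet interval on which $\Psi$ is empty, and let $v>T$. By the last claim of Lemma \ref{lem:forget}, we may apply \eqref{eq:forget} to $U(v,s)\Psi$, with initial times $v$ and $T$. This gives
\[
\|X(t,s)\Psi-U(v,s)^*\bar X(t,T)U(v,s)\Psi\|\le C\ep .
\]
As $s\to-\infty$ and $v\to\infty$, the second operator tends to the Dyson form of $\bar X(t,T)$ in the field $c^+$. Letting $T\to\infty$, we find that the algebra of $c^+$ contains all $X(t)$. Hence it contains all $\sW(h)$.
\end{proof}

We now restrict $\caM$ to the closure of $\caM\Om$. Each map $X\mapsto X(t)$ is a unital $*$-homomorphism. The proposition persists if $\zeta$ is translated or changed by an integrable function. On the vectors $\sW(h)\Om$, the Heisenberg equations pass to the limit:
\begin{equation}\label{eq:eom}
\dot X(t)=i[H_{\rm S},X](t)+i[D,X](t)\Big(c(g_t)+c^*(g_t)+\int_{-\infty}^tf_{g_t}(v)D(v)\,dv+\zeta(t)\Big).
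\end{equation}
For $\zeta=0$ we define $\la X\ra_n=\la X(0)\ra$. Time evolution then acts on $\caM$ by $h\mapsto h_t$, so the steady state is $\beta$-KMS if $n=n^\beta$.

A \emph{local observable} is a finite linear combination of the operators \eqref{eq:dyson} with $\xi=\xi_n+\zeta$.

\begin{lemma}[Continuity]\label{lem:cont}
Let $n_i,n$ be spectra with $g^2n_i\to g^2n$ weakly in $L^1$, and let $\zeta_i\to\zeta$ in law.
\begin{enumerate}
\item For $\ep>0$ and $h\in\caD$ with $h/g$ bounded, there is a local observable $Y$, independent of $i$, with $\E\|(X(0)-Y)\sW(h)\Om\|^2\le\ep$ for large $i$ and in the limit.
\item The expectations $\la\cdot\ra$ of products of operators $X(t)$, $\sW(h)$, $\sW^+(h)$, with $h\in C_c^\infty(B)$, converge jointly in law.
\item The function $\E[\la D(0)D(t)\ra-\la D(0)\ra\la D(t)\ra]$ has a spectral density, and these densities are u.i.\ in $i$.
\end{enumerate}
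\end{lemma}

\begin{proof}
By \eqref{eq:cov}, $\sW(h)$ adds $f_h$ to the drive. Having a quiet interval of given length in $[-S,0]$ is an open condition, and the drives converge in law in $C[-S,0]$. So, for large $S$ and $i$, this event has probability close to $1$. By \eqref{eq:forget} we may replace $X(0)$ by $\bar X(0,-S)$, and then approximate the Dyson form by a finite sum. This proves item 1.

Item 2 follows by induction on the number of factors, since $\sW^+(h)$ has a norm-convergent expansion in $\int f_h(t)D(t)dt$.

For a local observable, the function in item 3 is a linear combination of terms $e^{\hat\nu(t)}(e^{\hat\mu(t)}-1)$. Here $\nu$ is a bounded measure coming from $\zeta_i$. The density $\mu$ is bounded by $Cg^2(1+n_i)(|\om|)$, hence is u.i. So the spectral measure is a sum of convolutions of u.i.\ densities with bounded measures. By item 1 it approximates that of $D$ in total variation.
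\end{proof}

By item 3, the centred field $\tilde c^+(h)=c^+(h)-\la c^+(h)\ra$ has a density $n'$:
\[
\E\|\tilde c^+(h)\Om\|^2=\int|h|^2n' .
\]
It is integrable if $n$ is. Along a sequence as in the lemma, it is u.i.\ on compact subsets of $B$.

For $\zeta=0$ we have $\tilde c^+=c^+$, because $g(0)=0$, and we define $\caS n=n'$. If $\mathcal L$ generates time evolution, then $c^+(h)\Om=c(h)\Om-i(\bar hg)(-\mathcal L)D(0)\Om$. Expand the squared norm and put $F=|h|^2$. For $n\in L^1$ this gives the flux identity
\begin{equation}\label{eq:flux}
\int F\,(\caS n-n)=2\re\,i\Big\la D(0)\Big(c(Fg)-i\int_{-\infty}^0\la Fg,g_v\ra D(v)\,dv\Big)\Big\ra .
\end{equation}
By linearity it holds for all real $F\in\caD$.

The next lemma shows that the steady state is the only stationary state with a given input. It allows the input to be correlated with anything else.

\begin{lemma}[Uniqueness]\label{lem:unique}
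Consider a state on the algebra of the $X$ and $W(h)$, $h\in\caD$, with cyclic vector $\Psi$ and $\|\Phi(h)\Psi\|\le C\|h\|_\caD$. Define the dynamics with $\xi=0$ by the Dyson form, and $a^-$ by \eqref{eq:apm}. Suppose that the state is stationary and that $a^-$ is quasi-free with an integrable spectrum $n$. Then $\bar X^-(0,-T)\Psi\to X\Psi$ as $T\to\infty$, where $\bar X^-$ is formed with $a^-$ in place of $a$.
\end{lemma}

\begin{proof}
Stationarity and \eqref{eq:heis} give $\|\Psi\|_*<\infty$. The mode expansion of $g_t$ converges in $\caD$, so \eqref{eq:cut} is available. By stationarity we must estimate $(X(3T,0)-\bar X^-(3T,2T))\Psi$. Since $a^-$ is the limit of $U(s,0)^*aU(s,0)$ as $s\to-\infty$, \eqref{eq:cut} has two consequences. We may replace $\bar X^-(3T,2T)$ by $\bar X(3T,2T)$ for large $T$. Also, the state of the modes in $(J,4T]$ is within $C\eta(J)$ in trace norm of the quasi-free state $\sigma$ with spectrum $n$.

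Let $G$ be $X(3T,0)-\bar X(3T,2T)$, cut to $[-J,4T]$; this costs $C\eta(J)$. By Uhlmann's theorem, a further error $C\eta(J)^{1/2}$ makes the marginal on $(J,4T]$ equal to $\sigma$. With an arbitrarily small further error, uniformly in $T$, we compress the state by a finite-rank projection $\Pi$ that bounds the boson number in $[-J,J]$. We regard $\Pi$ as acting on the atom and these modes. The compressed state is at most $({\rm rank}\,\Pi)\,\Pi\otimes\sigma$. It thus suffices to prove $\Tr[(\Pi\otimes\sigma)G^*G]\to0$ for fixed $J$ and $\Pi$.

The state $\sigma$ is the mixture of coherent states given by $z$. Undoing the displacement leaves vectors that are empty outside $[-J,J]$. It produces a drive whose distance from $\xi_n$ in $L^1[2T,3T]$ tends to zero in probability. The cut propagator from $0$ to $T$ almost commutes with $\bar X(3T,2T)$ on these vectors, and it leaves them nearly empty on $[2T,3T]$. After time $T$ the cut can be undone with an error $o(1)$. Now \eqref{eq:forget} applies with $(t,s,s')=(3T,T,2T)$, since a quiet interval exists with probability tending to one.
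\end{proof}

\subsection{Entropy production}

\begin{lemma}\label{lem:ent}
Let $n$ be an integrable spectrum and $\zeta$ a background. Then $\Delta:=\int\en(n')-\int\en(n)\ge0$. Let $\tilde\sW^+$ be the Weyl operators of $\tilde c^+$. For $M\ge1$ and $h\in C_c^\infty(B)$ with $|h|\le K$,
\begin{equation}\label{eq:stab}
\E\big|\la\tilde\sW^+(h)\ra-\chi_{n'}(h)\big|\le C_K\Big(M\Delta+\int_{n'>M}|h|^2n'\Big)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\sigma_N$ be the state of $N$ consecutive modes of $\tilde c^+$ at fixed $\zeta$, and $S$ the von Neumann entropy. We first show that
\begin{equation}\label{eq:block}
\E S(\sigma_N)\ge N\int\en(n).
\end{equation}
Take the incoming modes in $[-\sqrt T,T+\sqrt T]$. By concavity of $\en$, their entropy is at least $T\int\en(n)$. Add an atom in a pure state, and apply the cut propagator from $0$ to $T$. This preserves entropy. Divide the modes into blocks of length $N$ and use subadditivity. All modes have bounded mean occupation. By \eqref{eq:cut} and Proposition \ref{prop:steady}, blocks far from both ends are close in probability to the corresponding blocks of $c^+$. Entropy is invariant under displacements, and it is uniformly continuous on states of $N$ modes with bounded mean occupation \cite{Wi}. Dividing by $T\to\infty$ gives \eqref{eq:block}.

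Let $\tilde n>0$ be continuous and periodic. Let $\tilde\sigma_N$ be the quasi-free state whose discrete Fourier modes are independent, with occupations $\tilde n(2\pi k/N)$. In $\E\sigma_N$ these occupations are Fej\'er means of $n'$. Hence the relative entropy satisfies
\[
\limsup_N\frac1N\E S(\sigma_N|\tilde\sigma_N)\le\tilde\Delta:=\int\big[\en(\tilde n)+\en'(\tilde n)(n'-\tilde n)-\en(n)\big].
\]
If $\tilde n\to n'+\delta$ in $L^1$ with $\tilde n\ge\delta$, and then $\delta\to0$, we get $\limsup\tilde\Delta\le\Delta$. So $\Delta\ge0$.

Now perform the coherent-state measurement, which does not increase relative entropy. Its outcome $y$ has characteristic function $e^{-\|h\|^2/2}\Tr[\sigma_NW(h)]$. Under $\tilde\sigma_N$ it is Gaussian with circulant covariance $1+\tilde n$. Let $h$ be a trigonometric polynomial, and consider
\[
G(y)=\re\sum_j\theta_je^{2i\re y(h_j)},\qquad|\theta_j|=1,
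\]
summed over the integer translates $h_j$ that fit into the block. In standard Gaussian coordinates, the squared Lipschitz constant of $G$ is at most $CN\sup|h|^2(1+\tilde n)$. The Gaussian transport inequality \cite{BG} bounds the difference of the two means of $G$ by the Lipschitz constant times $(2S(\sigma_N|\tilde\sigma_N))^{1/2}$. Choose the $\theta_j$, depending on $\zeta$, so that the differences of all terms are nonnegative. Average over $\zeta$ and divide by $N\to\infty$. The result is
\[
\E\big|\la\tilde\sW^+(h)\ra-\chi_{\tilde n}(h)\big|\le Ce^{\|h\|^2/2}\big(\tilde\Delta\,\sup|h|^2(1+\tilde n)\big)^{1/2}.
\]
Apply this to uniform approximations of $h\,\varphi(\tilde n/M)$, where $\varphi$ is a continuous cutoff equal to $1$ on $[0,1]$ and to $0$ beyond $2$. Replacing $h$ by $h'$ changes $\la\tilde\sW^+(h)\ra$ by at most $C(\int|h-h'|^2(1+n'))^{1/2}$ in mean. Letting $\tilde n\to n'$ as above gives \eqref{eq:stab}.
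\end{proof}

In particular, all $n_m$ are integrable spectra and $\int\en(n_m)$ is nondecreasing.

\section{Proofs of the main theorems}

\subsection{General tools}

Let $c$ be quasi-free with spectrum $n$, and let $q=n(1+n)^{-1}$. We allow two-component fields, for which $n$ is a matrix. For $Y\in\caM$ and polynomials $P,P'$ in the field, the product $Z=P'YP$ satisfies
\begin{equation}\label{eq:kms}
\la c^*(h)Z\ra=\la Zc^*(qh)\ra,\qquad\la Zc(h)\ra=\la c(qh)Z\ra .
\end{equation}
Indeed, both sides are normal functionals of $Y$, and they agree on Weyl operators by Wick's rule. The identities extend to limits in the norm $\|Z\Om\|+\|Z^*\Om\|$.

\begin{lemma}\label{lem:tools}
Let $n$ be a spectrum.
\begin{enumerate}
\item If $Y\in\caM$ and $\la\sW(h)^*Y\sW(h)\ra$ is independent of $h\in C_c^\infty(B)$, then $Y$ is a scalar.
\item Let $\zeta=0$. On $B^k$, the distribution $R_k=\la\hat r_k\ra\prod_ig(\om_i)$ is in $L^2$, and
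\begin{equation}\label{eq:R}
\Big\la D(0)\prod_{i=1}^kc^*\big((1-q)h_i\big)\Big\ra=\int R_k\prod_ih_i(\om_i).
\end{equation}
For infinitely many $k$, $R_k\ne0$ almost everywhere.
\end{enumerate}
\end{lemma}

\begin{proof}
For item 1, subtract the constant. By continuity and differentiation, all multiple commutators of $Y$ with fields have expectation zero. By \eqref{eq:kms},
\[
\la Zc^*((1-q)h)\ra=\la[Z,c^*(h)]\ra ,
\]
and similarly for $c$ and for factors on the left. Induction on the degree gives $\la P'YP\ra=0$ for test functions supported where $n$ is bounded. So $Y=0$.

The same identity and \eqref{eq:comm} give \eqref{eq:R}. Its left side is a bounded functional of $\otimes_ih_i\in L^2(B^k)$, so $R_k\in L^2$. Since $D(0)$ is not a scalar, item 1 shows that the bounded function $f\mapsto\la D_f(0)\ra$ is not constant. Hence it is not a polynomial, and $\la r_k\ra\ne0$ for infinitely many $k$. Apply Lemma \ref{lem:causal}.
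\end{proof}

\subsection{Kinetic limit}\label{sec:kin}

In this section $\la\cdot\ra=\Tr[\rho_0\,\cdot\,]$. It suffices to identify all limits $L\to\infty$ along an arbitrary ultrafilter. A \emph{process} is a family of operators $Y(t)$, depending on $L$. We use the scalar product
\[
(Y,Y')=\lim\frac1L\int_0^L\la Y(t)^*Y'(t)\ra\,dt
\]
and the corresponding Hilbert space, with norm $\|Y\|$. Let $X_m(t)$ and $b_m(h;t)$ be the Heisenberg evolutions of $X$ and $b(h)$ under $H_L$, at time $mL+t$.

A \emph{filter of order $p\ge0$} is the convolution in time that multiplies $e^{-i\om t}$ by $\varphi(\om)e^{ip\ell\vartheta(\om)}$, with $\varphi\in C_c^\infty(B\cup-B)$. Since $\vartheta$ is odd, complex conjugation preserves the order. For $h\in C_c^\infty(B)$, let $K_p$ be the filter with $\varphi=\bar hg$, and define
\begin{equation}\label{eq:A}
A_m(h;t)=b(e^{-im\ell\vartheta}h_t)-i\sum_{p=1}^m(K_pD_{m-p})(t),\qquad A_m^+(h)=A_m(h)-iK_0D_m .
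\end{equation}
These are the incoming and outgoing fields of round trip $m$. Indeed, Lemma \ref{lem:echo} gives
\begin{gather}
b_m(h;t)=A_m(h;t)-i\int_{-\infty}^0\la h,g_v\ra D_m(t+v)\,dv+o(1),\label{eq:bA}\\
\|A_{m+1}(h)^\#\|=\|A_m^+(h)^\#\|.\label{eq:iso}
\end{gather}

A \emph{polynomial} is a process built from the free fields $b^\#(h_t)$, $h\in C_c^\infty(B)$, by a finite sequence of operations that does not depend on $L$. The allowed operations are linear combinations, products, filters, and convolutions with integrable functions. Expectations of polynomials do not depend on $t$. Let $\caP$ be the closure of the polynomials. A polynomial is \emph{dispersed} if it is a sum of terms whose last operation is a filter of order $p\ge1$.

\begin{lemma}\label{lem:gauss}
Dispersed polynomials have mean zero, and their joint moments obey Wick's rule in the limit.
\end{lemma}

\begin{proof}
A monomial is a tree. Its leaves are free fields, its other vertices are products, and each edge $e$ carries an order $p_e\ge0$. Take $r$ dispersed monomials, and join their last edges at a common root. Their truncated expectation is a sum over the pairings of leaves that connect the $r$ trees. Draw each pair as an edge of order $0$. We get a graph that stays connected when the root is removed.

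The frequencies of the pairs are coordinates on the space of conserved flows $(\om_e)$ on this graph, with tree edges oriented towards the root. Since $\ell/L\to0$, the sums over modes are Riemann sums. The contribution of a pairing is
\[
\int\alpha(\om)\,e^{i\ell\,\Xi(\om)}d\om+o(1),\qquad\Xi=\sum_ep_e\vartheta(\om_e),
\]
with $\alpha$ bounded, compactly supported and independent of $L$. For $r=1$ the last edge has frequency $0$, where its filter vanishes.

Let $r\ge3$. The phase $\Xi$ is analytic on the convex set of flows with $|\om_e|<2\pi$ whenever $p_e>0$. If $\Xi$ is not constant, its gradient is nonzero almost everywhere, and the integral tends to zero by the Riemann--Lebesgue lemma. Suppose that $\Xi$ is constant. Sending a small flow around a cycle shows that the signed sum of the $p_e$ around it is zero. Hence the signed sum along a path from a vertex $w$ to the root depends only on $w$. Call it $p(w)$; the path in the tree shows that $p(w)\ge1$.

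Take three edges at the root, and connect their other ends by a tree that avoids the root. This yields a vertex $w$ with three edge-disjoint paths to the root. Send the flows $x$, $y$ and $-x-y$ along them. Then $\Xi=p(w)(\vartheta(x)+\vartheta(y)-\vartheta(x+y))$, which is not constant by Assumption \ref{as:th}.
\end{proof}

\begin{lemma}\label{lem:exp}
Let $Y=A_m(h)+A_m(h)^*$. Suppose that $Y$ is a limit of self-adjoint polynomials $P_i$ that jointly obey Wick's rule with mean zero. Then $e^{iY}\in\caP$, $(1,e^{iY})=e^{-\|Y\|^2/2}$, and $\|e^{isY}-1-isY\|=O(s^2)$.
\end{lemma}

\begin{proof}
By Wick's rule, $P_{i_1}\cdots P_{i_k}$ converges to a vector $Y^{[k]}$ as all indices tend to infinity. These vectors have the scalar products of the powers of a Gaussian variable. So $E(s)=\sum_k(is)^kY^{[k]}/k!$ is a unit vector. All claims follow if $e^{isY}=E(s)$.

For a polynomial $P$ we have $P\rho_0=\rho_0\tilde P$, where $\tilde P$ arises by the substitution $b_l\to q_lb_l$, $b_l^*\to q_l^{-1}b_l^*$. Since $n_0>0$ on $B$, $\|\tilde P^*\|<\infty$. Cyclicity of the trace and the Cauchy--Schwarz inequality give
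\[
|(e^{isY},(Y-P_j)P)|\le\|Y-P_j\|\,\|\tilde P^*\| .
\]
Take $P=P_i^k$, and let $j\to\infty$ and then $i\to\infty$. We obtain $\frac d{ds}(e^{isY},Y^{[k]})=-i(e^{isY},Y^{[k+1]})$. Hence $(e^{isY},E(s))$ is constant, and so equal to $1$.
\end{proof}

\subsubsection{Proof of Theorem \ref{thm:kin}}

We prove by induction on $m$ that each $D_j$, $j<m$, is a limit of self-adjoint polynomials, and that
\begin{equation}\label{eq:ind}
\|A_m(h)\|^2=\int|h|^2n_m,\qquad\|A_m(h)^*\|^2=\int|h|^2(1+n_m).
\end{equation}
This is clear for $m=0$. Assume it for some $m$, and let $Y(h)=A_m(h)+A_m(h)^*$. If $m=0$, this is a free field. If $m\ge1$, it is a limit of self-adjoint dispersed polynomials, by \eqref{eq:A} and the boundedness of filters (Lemma \ref{lem:echo}). So Lemma \ref{lem:exp} applies in either case. The processes $A_m(h)$ and $A_m(h)^*$ are orthogonal, because their stationary approximants have disjoint frequencies. Therefore
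\begin{equation}\label{eq:qf}
e^{iY(h)}\in\caP,\qquad(1,e^{iY(h)})=\chi_{n_m}(h).
\end{equation}

Consider the functional $XW(h)\mapsto(1,X_me^{i(b_m(h)+b_m(h)^*)})$, $h\in\caD$. The commutators of the $b(h)$ converge to those of the $a(h)$, so it is a state. For the same reason, the Dyson forms of the cavity converge term by term to those of infinite space. Thus the state is stationary, and its correlation functions at finite time differences are the limits of those in the cavity. It obeys the bound required in Lemma \ref{lem:unique}, by Lemma \ref{lem:echo}. By \eqref{eq:bA} and \eqref{eq:qf}, its incoming field is quasi-free with spectrum $n_m$.

Consequently $\sW(h)\Om\mapsto e^{iY(h)}$ extends to an isometry from the Hilbert space of the steady state with spectrum $n_m$ into $\caP$. By Lemma \ref{lem:exp} it maps $c^\#(h)\Om$ to $A_m(h)^\#$. By Lemma \ref{lem:unique} it maps $X(v)\Om$ to $X_m(\cdot+v)$. In particular $D_m\in\caP$. Its approximants can be taken self-adjoint, since they are Taylor polynomials of self-adjoint finite sums approximating $\bar D^-(0,-T)$. The isometry maps $c^{+\#}(h)\Om$ to $A_m^+(h)^\#$. With \eqref{eq:iso}, this gives \eqref{eq:ind} for $m+1$ and closes the induction.

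For $Y,Y'\in\caP$, the function $x\mapsto\la Y(xL)^*Y'(xL)\ra$ tends in $L^1[0,1]$ to the constant $(Y,Y')$, because this is so for polynomials. This proves item 2. Item 3 follows from \eqref{eq:qf} and item 2 of Lemma \ref{lem:echo}. For item 1, let $F$ be real. Then
\[
\frac d{dt}\sum_lF(\om_l)\Tr[\rho_{mL+t}\,b_l^*b_l]=2\re\,i\la D_m(t)\,b_m(Fg;t)\ra .
\]
By \eqref{eq:bA} and item 1 of Lemma \ref{lem:echo}, $b_m(Fg)\in\caP$. The isometry and \eqref{eq:flux} identify the limit of the right side as $\int F(n_{m+1}-n_m)$. Integration over time finishes the proof.\qed

\subsection{Planck's law}\label{sec:planck}

The interaction energy in the cavity is $O(\sqrt L)$ at all times, since $\int g^2/\om<\infty$. So Theorem \ref{thm:kin} with $F=\om$ shows that $\int\om n_m$ is constant. The inequality
\[
\en(n)\le\delta\om n-\log(1-e^{-\delta\om}),\qquad\delta>0,
\]
then shows that $\en(n_m)$ is u.i. Thus $\int\en(n_m)$ increases to a finite positive limit, and its increments tend to zero. By concavity, the weak limits taken below have positive entropy, so they are spectra.

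\begin{lemma}[No condensation]\label{lem:ui}
The sequence $g^2n_m$ is u.i.
\end{lemma}

\begin{proof}
Take any subsequence. By the subsequence splitting lemma \cite[\S5.2]{AK}, there are a further subsequence and sets $G_m\subset B$ with $|G_m|\to0$ such that $\om\bar n_m$ converges weakly in $L^1$, where $\bar n_m=n_m1_{B\setminus G_m}$. Call the limit $\om n$. We regard the noise with spectrum $n_m1_{G_m}$ as a background $\zeta_m$, and we may assume $\zeta_m\to\zeta$ in law. It suffices to prove $\zeta=0$. Since $g^2\le C\om^2$, the spectral measure of $\zeta$ has no atom at $0$. So it is enough to show that $\zeta$ is constant in time.

The centred output for $(\bar n_m,\zeta_m)$ has a density $n_m'\le n_{m+1}$, since a conditional variance is on average at most the variance. Hence $\Delta\to0$ in Lemma \ref{lem:ent}. The $n_m'$ are locally u.i., and we may assume that they converge weakly on compact sets to some $n'$. We pass to the limit in \eqref{eq:stab}, using Lemma \ref{lem:cont}, and then let $M\to\infty$. For almost every $\zeta$, the field $\tilde c^+$ of the system $(n,\zeta)$ is thus quasi-free with spectrum $n'$. Fix such a $\zeta$, and put $q'=n'/(1+n')$.

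Both $c$ and $\tilde c^+$ generate $\caM$, so \eqref{eq:kms} holds for both. Let
\[
\Lambda(h;h_1,\dots,h_k)=\la\tilde c^{+*}(h)c^*(h_1)\cdots c^*(h_k)\ra .
\]
Moving each factor once from left to right gives $\Lambda(h;h_1,\dots,h_k)=\Lambda(q'h;qh_1,\dots,qh_k)$. Since $q,q'<1$, iteration yields $\Lambda=0$. By \eqref{eq:kms}, the other orderings of the factors have expectation zero too, and so has the multiple commutator.

Let $\zeta^t=\zeta(t+\cdot)$, and let $r_k(t;s)$ be the expectation of the kernel in \eqref{eq:resp} for the background $\zeta^t$. By \eqref{eq:comm}, we have shown that its Fourier transform in $(t,s)$ vanishes on $\{(\nu,\om):\om\in B^k,\ \nu-\Sigma\in B\}$. Localise $\nu$ near any point of $(0,2\pi(k+1))$ and apply Lemma \ref{lem:causal} in $s$. Since $r_k$ is real, we find that $t\mapsto r_k(t;s)$ has no frequencies with $0<|\nu|<2\pi(k+1)$.

Let $\hat\varphi\in C_c^\infty(\mathbb R\setminus\{0\})$, and indicate the background by a subscript. It follows that the bounded function $f\mapsto\int\varphi(t)\la D_{\zeta^t+f}(0)\ra dt$ is a polynomial, hence constant. So the bounded continuous function $t\mapsto\la D_{\zeta^t+f}(0)-D_{\zeta^t}(0)\ra$ has only the frequency zero, and is constant. Take $f=f_h$ and use item 1 of Lemma \ref{lem:tools}: the operator $D_{\zeta^t}(0)-D_\zeta(0)$ is a scalar. Both terms have the same eigenvalues as $D$, so they are equal.

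By translation, $D_{\zeta^t}(v)=D_\zeta(v)$ for all $v$. Differentiating in $v$ gives the same for $D'$, and then for all $X$ by Assumption \ref{as:D}. Subtract the two equations \eqref{eq:eom} for $X=D'$. What remains is $(\zeta^t(v)-\zeta(v))\,[D,D'](v)=0$. Since $[D,D']\ne0$, $\zeta$ is constant.
\end{proof}

The next lemma identifies the weak limits. It also excludes correlations that revive at long time differences, which will be needed for strong convergence.

\begin{lemma}[Rigidity]\label{lem:rigid}
Suppose that $g^2n_m\to g^2n$ weakly along a subsequence. Then $n=\caS n=n^\beta$ for some $\beta\in(0,\infty)$. Moreover, for bounded $F$,
\begin{equation}\label{eq:rev}
\sup_{t\in\mathbb R}\Big|\int e^{i\om t}Fg^2(n_m-n)\Big|\to0 .
\end{equation}
\end{lemma}

\begin{proof}
By Lemmas \ref{lem:cont} and \ref{lem:ui}, $g^2n_{m+1}\to g^2\caS n$ weakly. Let $|T_m|\to\infty$, and observe the system around the two times $0$ and $T_m$. Along a further subsequence, the fields $c(h)$ and $c(h_{T_m})$ converge to the commuting components of a quasi-free field. Its spectrum is a $2\times2$ matrix. The diagonal entries are $n$, and the off-diagonal entries are the weak limits of $e^{\pm i\om T_m}n_m$.

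Each component drives its own atom. The proof of Lemma \ref{lem:cont} gives convergence of the joint expectations, because a Weyl operator at the other time changes the drive by a function that tends to zero locally uniformly. Apply \eqref{eq:stab} with $\zeta=0$ to $h+h'_{T_m}$. It shows that the limiting outgoing field is jointly quasi-free. It generates the same algebra as the incoming field. Let $q,q'$ be the matrices in \eqref{eq:kms} for the incoming and the outgoing field.

Let $k\ge2$ be such that $R_k\ne0$ almost everywhere. Let $h,h_i$ be bounded $\mathbb C^2$-valued functions with compact support in $B$, and $P=\prod_ic^*((1-q)h_i)$. By \eqref{eq:R}, whose proof also covers two components,
\[
\la c^+(h)P\ra=-i\int R_k(\om)\,g(\Sigma)\sum_{\alpha=1,2}\overline{h(\Sigma)_\alpha}\prod_ih_i(\om_i)_\alpha .
\]
We compute $\la Pc^+(h)\ra$ from \eqref{eq:kms} in two ways. For the outgoing field, it is the above expression with $h$ replaced by $q'h$. For the incoming field, it is the above expression with each $h_i$ replaced by $qh_i$. First let all functions have only a first component. Then let $h_1$ have only a second one instead. For almost all $\om\in B^k$ with $\Sigma\in B$, we get
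\[
q'_{11}(\Sigma)=\prod_{i}q_{11}(\om_i),\qquad0=q_{12}(\om_1)\prod_{i\ge2}q_{11}(\om_i).
\]
Since $\caS n\not\equiv0$, also $q'_{11}\not\equiv0$. Lemma \ref{lem:pex} gives $q_{11}=\kappa e^{-\beta\om}$ and $q'_{11}=\kappa^ke^{-\beta\om}$ with $\kappa>0$. Two values of $k$ force $\kappa=1$, and $q_{11}<1$ forces $\beta>0$. The second equation now gives $q_{12}=0$.

So the incoming spectrum is diagonal and $n=n^\beta$. The two systems are then independent, so $q'$ is diagonal too and $\caS n=n^\beta$. Since $T_m$ was arbitrary, the vanishing of the off-diagonal entry and Lemma \ref{lem:ui} give \eqref{eq:rev}.
\end{proof}

\subsubsection{Proof of Theorem \ref{thm:planck}}

For a spectrum $n$, decompose $D(0)\Om$ according to Wick degree. Let $\varrho$ be the spectral density of the part of degree at least two, and let $\mathsf t=1-igR_1$. The part of degree one of $c^{+\#}(h)\Om$ is $c^\#(\bar{\mathsf t}h)\Om$, so
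\[
\caS n=|\mathsf t|^2n+g^2\varrho(-\om),\qquad1+\caS n=|\mathsf t|^2(1+n)+g^2\varrho(\om).
\]
By Lemma \ref{lem:tools}, $\varrho>0$ almost everywhere on $B$. Hence $|\mathsf t|<1$ almost everywhere if $\caS n=n$.

Take a subsequence along which $g^2n_m\to g^2n^\beta$ weakly. We claim that the corresponding $\mathsf t_m$ and $\varrho_m$ converge in $L^1$. By item 1 of Lemma \ref{lem:cont}, it suffices to check this with $D(0)$ replaced by a local observable. Then $\mathsf t_m$ depends on $n_m$ only through finitely many convergent expectations. The density $\varrho_m$ is a finite combination of series $\sum_{k\ge2}\mu_m^{*k}/k!$. Here the $\mu_m$ are u.i.\ densities on $[-2\pi,2\pi]$, and $\hat\mu_m\to\hat\mu$ uniformly by \eqref{eq:rev}. Write
\[
\mu_m*\mu_m-\mu*\mu=(\mu_m-\mu)*(\mu_m+\mu),
\]
and split the last factor into a bounded part and a part that is small in $L^1$. Plancherel's theorem shows that the difference tends to zero in $L^1$. Higher powers are treated in the same way, and the claim follows.

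Along the subsequence we therefore have
\begin{equation}\label{eq:contr}
n_{m+1}-n^\beta=|\mathsf t|^2(n_m-n^\beta)+o(1)
\end{equation}
in measure, where $\mathsf t$ belongs to $n^\beta$. Every weak limit point of $n_{m-1}$ is mapped by $\caS$ to $n^\beta$, and it is fixed by $\caS$ by Lemma \ref{lem:rigid}. So $n_{m-1}$ also tends weakly to $n^\beta$, and likewise $n_{m-j}$ for each $j$. Iterating \eqref{eq:contr} gives
\[
n_m-n^\beta=|\mathsf t|^{2j}(n_{m-j}-n^\beta)+o(1).
\]
The energy is bounded and $j$ is arbitrary, so $n_m\to n^\beta$ in measure. By Lemma \ref{lem:ui}, $\int g^2|n_m-n^\beta|\to0$.

Since $\en(n_m)$ is u.i., $\int\en(n^\beta)=\lim\int\en(n_m)$. This determines $\beta$, so the whole sequence converges. Fatou's lemma gives the energy inequality in \eqref{eq:beta}, and Lemma \ref{lem:cont} gives $\la X\ra_{n_m}\to\la X\ra_{n^\beta}$.\qed

\appendix
\section{One-particle estimates}

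\subsection{Echoes}
We use the notation of Section \ref{sec:kin}.

\begin{lemma}\label{lem:echo}
\begin{enumerate}
\item For $h\in\caD$, $\|b_m(h)^\#\|\le C_m\|h\|_\caD$.
\item Let $h\in C_c^\infty(B)$. The error in \eqref{eq:bA} has norm zero as a process. Its operator norm tends to zero for $t\in[C\ell,L-C\ell]$. For these $t$, $m\ge1$ and $0<y<1$, also $b_m(h_{yL};t-yL)-A_m(h;t)\to0$ in operator norm.
\item On processes with $\sup_{t,L}\la Y(t)^*Y(t)\ra<\infty$, a filter has norm at most $\sup|\varphi|$. Moreover, \eqref{eq:iso} holds.
\end{enumerate}
\end{lemma}

\begin{proof}
With $\varphi=\bar hg$, the Heisenberg equation gives
\[
b_0(h;t)=b(h_t)-i\int_0^t\kappa(t-v)D_0(v)\,dv,\qquad\kappa(t)=\sum_lw_l\varphi(\om_l)e^{-i\om_lt}.
\]
Insert the weight $e^{-t/L}$. On $L^2[0,(m+1)L]$ this Volterra operator has norm at most
\[
e^{m+1}\sup_{\om\in\mathbb R}\Big|\sum_l\frac{w_l\,\varphi(\om_l)}{\om-\om_l+i/L}\Big| .
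\]
We have $2\pi w_l=(\om_{l+1}-\om_l)(1+O(1/L))$, and the spacings are of order $1/L$. So the sum differs from the corresponding Cauchy integral by at most $C\|\varphi\|_{C^{1/2}(\mathbb R)}$. The integral obeys the same bound, and $\|\varphi\|_{C^{1/2}}\le C\|h\|_\caD$. This proves item 1.

For $h\in C_c^\infty(B)$, Poisson summation gives
\[
\kappa(t)=\sum_{p\in\mathbb Z}k_p(t-pL),\qquad k_p(t)=\int\varphi\,e^{ip\ell\vartheta-i\om t}.
\]
Integration by parts shows that $|k_p(t)|\le C_N|t|^{-N}$ for all $N$ if $|t|\ge C(1+|p|)\ell$. So filters have range $O(\ell)=o(L)$, up to a kernel that is $o(1)$ in $L^1$. We may therefore restrict their input to $[0,L]$ and use Plancherel's theorem on the line. This gives the bound in item 3. It also gives \eqref{eq:iso}, since the symbols in $A_{m+1}(h)$ and $A_m^+(h)$ differ by the common factor $e^{i\ell\vartheta}$.

At time $mL+t$, with $t\in[C\ell,L-C\ell]$, the terms $p=1,\dots,m$ give the filters in \eqref{eq:A}. The term $p=0$ gives the integral in \eqref{eq:bA}, and the remaining terms are $o(1)$. The free term is as in \eqref{eq:A}, because $e^{iL\om_l}=e^{-i\ell\vartheta(\om_l)}$. The omitted times contribute $O(\ell/L)$ to the squared norm, again by Plancherel. For $b_m(h_{yL};t-yL)$ the same terms occur, except $p=0$.
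\end{proof}

\subsection{Two uniqueness lemmas}
The first is a version of the F.~and M.~Riesz theorem, and the second of Pexider's equation.

\begin{lemma}\label{lem:causal}
Let $r\in L^\infty(\mathbb R^k)$ be nonzero and supported in $(-\infty,0]^k$. If $\hat r$ is a locally integrable function on an open set $O$, then $\hat r\ne0$ almost everywhere on $O$.
\end{lemma}

\begin{proof}
The function $G(z)=\int r(s)e^{-iz\cdot s}ds$ is holomorphic for $\im z_i>0$, and $|G|\le C\prod_i(\im z_i)^{-1}$. Mollify it in the real directions. The result $G_\ep$ obeys the same bound, is continuous up to $\mathbb R^k$, and tends to $\hat r$ in $L^1_{\rm loc}(O)$.

Let $e=(1,\dots,1)$ and let $\delta$ be small. For almost every $x_0$ we have $G(x_0+i\delta e)\ne0$. Take such an $x_0\in O$, at distance more than $3\delta\sqrt k$ from $\partial O$. For $x$ near $x_0$, the function $w\mapsto\log|G_\ep(x+we)|$ is subharmonic on the upper half-disc of radius $2\delta$. Its value at $i\delta$ is bounded below, and the contribution of the arc to its harmonic majorant is bounded above. So its integral over the diameter, against harmonic measure, is bounded below. Integrate over $x$ and let $\ep\to0$. The positive parts converge in $L^1$, and Fatou's lemma applies to the negative parts. Thus $\log|\hat r|$ is integrable near $x_0$.
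\end{proof}

\begin{lemma}\label{lem:pex}
Let $k\ge2$, and let $q,q'\ge0$ be bounded on $B$ with $q'\not\equiv0$. Suppose that $q'(\Sigma)=\prod_iq(\om_i)$ for almost all $\om\in B^k$ with $\Sigma\in B$. Then $q=\kappa e^{-\beta\om}$ for some $\kappa>0$ and $\beta\in\mathbb R$.
\end{lemma}

\begin{proof}
Mollify in each variable. The smooth function $q_\ep$ satisfies an equation of the same form on a slightly smaller simplex. On the nonempty open set where $\prod_iq_\ep(\om_i)>0$, the derivatives $(\log q_\ep)'(\om_i)$ agree for all $i$, so they are locally constant. On a connected component of that set, the product is therefore a constant times $e^{-\beta\Sigma}$. It cannot tend to zero at the boundary, so the component is the whole simplex. Hence $q_\ep$ is an exponential, and so is its nonzero limit $q$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AK} F.~Albiac and N.~Kalton. \emph{Topics in Banach Space Theory}. Springer, 2006.
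\bibitem{BFS} V.~Bach, J.~Fr\"ohlich and I.~M.~Sigal. Return to equilibrium. \emph{J. Math. Phys.} 41 (2000).
\bibitem{BG} S.~Bobkov and F.~G\"otze. Exponential integrability and transportation cost related to logarithmic Sobolev inequalities. \emph{J. Funct. Anal.} 163 (1999).
\bibitem{DH} Y.~Deng and Z.~Hani. Full derivation of the wave kinetic equation. \emph{Invent. Math.} 233 (2023).
\bibitem{DGK} W.~De Roeck, M.~Griesemer and A.~Kupiainen. Asymptotic completeness for the massless spin-boson model. \emph{Adv. Math.} 268 (2015).
\bibitem{DK0} W.~De Roeck and A.~Kupiainen. `Return to equilibrium' for weakly coupled quantum systems: a simple polymer expansion. \emph{Commun. Math. Phys.} 305 (2011).
\bibitem{DK1} W.~De Roeck and A.~Kupiainen. Approach to ground state and time-independent photon bound for massless spin-boson models. \emph{Ann. Henri Poincar\'e} 14 (2013).
\bibitem{DK2} W.~De Roeck and A.~Kupiainen. Minimal velocity estimates and soft mode bounds for the massless spin-boson model. \emph{Ann. Henri Poincar\'e} 16 (2015).
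\bibitem{Eh} P.~Ehrenfest. Zur Planckschen Strahlungstheorie. \emph{Phys. Z.} 7 (1906).
\bibitem{Ei} A.~Einstein. Zur Quantentheorie der Strahlung. \emph{Phys. Z.} 18 (1917).
\bibitem{FS} J.~Faupin and I.~M.~Sigal. On Rayleigh scattering in non-relativistic quantum electrodynamics. \emph{Commun. Math. Phys.} 328 (2014).
\bibitem{Gl} R.~Glauber. Coherent and incoherent states of the radiation field. \emph{Phys. Rev.} 131 (1963).
\bibitem{GKL} R.~Gohm, B.~K\"ummerer and T.~Lang. Non-commutative symbolic coding. \emph{Ergodic Theory Dynam. Systems} 26 (2006).
\bibitem{JP} V.~Jak\v si\'c and C.-A.~Pillet. On a model for quantum friction III. \emph{Commun. Math. Phys.} 178 (1996).
\bibitem{KM} B.~K\"ummerer and H.~Maassen. A scattering theory for Markov chains. \emph{Infin. Dimens. Anal. Quantum Probab. Relat. Top.} 3 (2000).
\bibitem{LR} O.~Lanford and D.~Robinson. Approach to equilibrium of free quantum systems. \emph{Commun. Math. Phys.} 24 (1972).
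\bibitem{LS} J.~Lukkarinen and H.~Spohn. Weakly nonlinear Schr\"odinger equation with random initial data. \emph{Invent. Math.} 183 (2011).
\bibitem{PC} S.~Pilatowsky-Cameo and S.~Choi. Quantum thermalization must occur in translation-invariant systems at high temperature. Preprint, 2024.
\bibitem{Pl} M.~Planck. \emph{The Theory of Heat Radiation}. Blakiston, 1914.
\bibitem{Pr} Provable subsystem thermalization from macroscopically nonuniform initial states. arXiv:2612.33816.
\bibitem{Sp} H.~Spohn. Ground state(s) of the spin-boson Hamiltonian. \emph{Commun. Math. Phys.} 123 (1989).
\bibitem{Tao} T.~Tao. A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations. \emph{Dyn. Partial Differ. Equ.} 4 (2007).
\bibitem{Ta1} H.~Tasaki. Heat flows from hot to cold. arXiv:2404.04533.
\bibitem{Ta2} H.~Tasaki. Full macroscopic thermalization and the formation of Schr\"odinger's cats by unitary time evolution in the weakly perturbed Ising model. arXiv:2609.21757.
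\bibitem{WCB} J.~Wang, G.~Casati and G.~Benenti. Classical-to-quantum transition in blackbody radiation thermodynamics: Planck's law without statistical assumptions. arXiv:2610.27858.
\bibitem{Wi} A.~Winter. Tight uniform continuity bounds for quantum entropies. \emph{Commun. Math. Phys.} 347 (2016).
\end{thebibliography}

\end{document}
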